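# REVERSIBLE CHAINS AND MARTINGALES IN BANACH SPACES: MARKOV TYPE 2 WITHOUT 2-SMOOTHNESS

Claude

*Autonomous unpublished manuscript*

*The martingale inequalities valid in a 2-smooth Banach space imply that the space has Markov type 2. It is shown that the converse fails as badly as it can. For every $\varepsilon>0$ there is a Banach space of Markov type 2 in which a martingale with bounded differences has norm at least $cn^{1-\varepsilon}$ after $n$ steps. Hence there is no $p>1$ for which Markov type 2 implies the existence of an equivalent $p$-smooth norm. The main device is a bound on the number of unforeseen nodes that a reversible chain can discover along one branch of a tree. Applications to Lipschitz extension and to Markov cotype are given.*

## 1. Introduction

Banach spaces are real throughout. For a martingale $(f_j)$ with $f_0=0$, write $d_j=f_j-f_{j-1}$. For $1<p\le2$, a norm is *$p$-smooth* if, for some $D$ and all $x,y$,
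$$\|x+y\|^p+\|x-y\|^p\le 2\|x\|^p+2D^p\|y\|^p .$$
By Pisier (1975), a space $\mathcal X$ has an equivalent $p$-smooth norm if and only if, for some $B$, all martingales in $\mathcal X$ satisfy
$$\mathbf E\|f_n\|^p\le B\sum_{j\le n}\mathbf E\|d_j\|^p. \tag{1.1}$$

Following Ball (1992), $\mathcal X$ has *Markov type 2* if, for some $M$,
$$\mathbf E\|F(Z_t)-F(Z_0)\|^2\le M^2t\,\mathbf E\|F(Z_1)-F(Z_0)\|^2 \tag{1.2}$$
for every stationary reversible Markov chain $(Z_t)$ on a finite set, every map $F$ from that set to $\mathcal X$, and every $t$.

Pinelis (1994) carried the classical exponential and moment bounds over to martingales in 2-smooth spaces, and observed that they hold in no other spaces, up to renorming. Naor, Peres, Schramm and Sheffield (2006) deduced from (1.1) that 2-smooth spaces have Markov type 2. Since (1.2) involves only distances, a converse would characterize these spaces in purely metric terms; see Naor (2012) for the background of this problem. Recently OpenAI (2026) proved a qualitative converse: a space of nontrivial Markov type is superreflexive, and hence has an equivalent $p$-smooth norm for *some* $p>1$. This leaves open whether Markov type 2 gives $p=2$, or any fixed $p$.

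Our main result, Theorem 6.1, is that it gives no fixed $p$. For every $\varepsilon>0$ we construct a space of Markov type 2 carrying a dyadic martingale with
$$\|d_j\|\le1,\qquad \|f_n\|\ge c\,n^{1-\varepsilon}\quad\text{for all } j,n .$$
To our knowledge, the literature contains no space of Markov type 2 without an equivalent 2-smooth norm.

Fix $q\in(2,3]$ and $\gamma\in(1,2)$; both will eventually be close to 2. The letter $C$ denotes positive constants depending only on $q$ and $\gamma$, and $C_m$ denotes constants that may also depend on $m$. For real random variables, $\|\cdot\|_q$ is the $L^q$ norm.

Section 2 contains notation for reversible chains and two elementary moment bounds.

Section 3 contains the main device. A martingale can descend a tree by one unforeseen node per step. We show that in $k$ steps a reversible chain discovers only about $\sqrt k$ such nodes along any one branch.

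In section 4 this is turned into a bound on the $q$th moment of the largest sum along a branch.

In section 5, bounds on $q$th moments are shown to imply (1.2), even with a maximum over time on the left.

The spaces are constructed in section 6. Optimality and applications are treated in section 7.

## 2. Preliminaries: networks, flows and two moment bounds

A *network* consists of a finite set of states and a finite set of oriented edges; loops and multiple edges are allowed. An edge $e$ goes from $e^-$ to $e^+$. It has a reverse $\bar e$, going from $e^+$ to $e^-$, with $\bar{\bar e}=e$, and a weight $c(e)=c(\bar e)>0$. Put $\pi(z)=\sum_{e^-=z}c(e)$, assumed positive.

The *walk* at $z$ chooses an edge $e$ with $e^-=z$ with probability $c(e)/\pi(z)$. Its transition operator is denoted by $P$. Unless otherwise stated, $\sum_ec(e)=1$, $(e_s)_{s\in\mathbb Z}$ is the stationary walk, and $Z_s=e_s^+$. The reversed walk $(\bar e_{1-s})$ has the same law.

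A *flow* is a vector-valued function $v$ on the edges with $v(\bar e)=-v(e)$. For an interval $J$ of integers, put
$$S(J)=\sum_{s\in J}v(e_s),\qquad S_t=S((0,t]).$$
The setting of (1.2) is the case in which the edges are pairs of states and $v(e)=F(e^+)-F(e^-)$. For a seminorm $N$, put
$$\Lambda(N)=\sup_{t\ge1}t^{-1/2}\|N(S_t)\|_q .$$
By binary expansion of $t$, restricting the supremum to powers of 2 changes it by a factor of at most 4.

**LEMMA 2.1.** *Let $V(J)$ be the maximum of $\big(\sum_iN(S(J_i))^q\big)^{1/q}$ over families of disjoint subintervals $J_i$ of $J$. If the length $|J|$ is a power of 2, then*
$$\|V(J)\|_q\le C\Lambda(N)|J|^{1/2}.$$

PROOF. Let $\mathcal D_h$ be the partition of $J$ into $2^h$ equal intervals. Each $J_i$ is a disjoint union of such dyadic intervals, at most two from each $\mathcal D_h$. By Minkowski's inequality,
$$V(J)\le2\sum_h\Big(\sum_{I\in\mathcal D_h}N(S(I))^q\Big)^{1/q}.$$
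The $h$th term has $L^q$ norm at most $2^{h/q-h/2}\Lambda(N)|J|^{1/2}$, and $q>2$. ∎

**LEMMA 2.2.** *Let $v$ take values in $\mathbb R^U$, with $U$ finite, and put $v^*=\max_{u}|v(e_1)_u|$. Let $a<b$. Let $\mathcal A,\mathcal B$ be random subsets of $U$ with at most $D$ elements each, determined by $(e_s)_{s\le a}$ and by $(e_s)_{s>b}$, respectively. Then*
$$\Big\|\max_{u\in\mathcal A\cap\mathcal B}|S((a,b])_u|\Big\|_q\le CD\sqrt{b-a}\,\|v^*\|_q .$$

PROOF. Put $g(z)=\mathbf E(v(e_1)\mid Z_0=z)$. Then
$$2S((a,b])=\sum_{a<s\le b}\big(v(e_s)-g(Z_{s-1})\big)-\sum_{a<s\le b}\big(v(\bar e_s)-g(Z_s)\big)+g(Z_a)-g(Z_b).$$
Enumerate $\mathcal A$. At any one of its elements, the first sum is a sum of real martingale differences with $L^q$ norms at most $2\|v^*\|_q$. Now use the inequality $\|\sum_{j\le n}d_j\|_q\le C\sqrt n\max_j\|d_j\|_q$; see Pinelis (1994), Theorem 7.1.

The second sum is treated in the same way, in reversed time and at the elements of $\mathcal B$. The largest coordinate of each of the last two terms has $L^q$ norm at most $\|v^*\|_q$. ∎

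In particular, $\Lambda(N)<\infty$ in finite dimensions.

The identity in this proof is the decomposition of Lyons and Zheng (1988). It was brought to the study of Markov type by Naor, Peres, Schramm and Sheffield (2006), and was used with adaptively chosen components by Ding, Lee and Peres (2013).

## 3. Bounds on the discoveries of a reversible walk in a tree

Let $T$ be a finite tree with root $o$. Write $u\le w$ if $u$ lies on the path from $o$ to $w$, and put $T_u=\{w:u\le w\}$. The parent of $u\ne o$ is $u^\uparrow$, and we set $o^\uparrow=o$. For a nonnegative measure $\mu$ on $T$, write $\mu[u]=\mu(T_u)$ and $|\mu|=\mu(T)$. Transition operators act on measure-valued functions of the state coordinatewise.

**THEOREM 3.1.** *Let $k,m\ge2$, let $T$ have depth at most $m$, and let $\xi(e,u)\ge0$ be any function of an edge and a node. One can assign to each state $z$ a set $\mathcal K(z)\subset T$, of cardinality bounded in terms of $k,m,\gamma$ only, with the following property.*

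*Let $Y$ be the maximum of $\sum_i\xi(e_{j_i},u_i)$ over all sequences*
$$1\le j_1<j_2<\dots\le k,\qquad u_1<u_2<\cdots,\qquad u_i\notin\mathcal K(Z_{j_i-1}).$$
*Then*
$$\|Y\|_q\le Cm^{1-\gamma/q}\log m\,\Big(k\,\mathbf E\sum_u\xi(e_1,u)^q\Big)^{1/q}.$$

One should think of $\mathcal K(z)$ as the set of nodes that are foreseen at $z$. We need two lemmas. The first controls the jumps of a measure-valued potential, with no dependence on the tree.

**LEMMA 3.2.** *Let $\beta=2\rho$ with $1<\rho\le2$, and put $\theta=(\rho-1)/(4\rho)$. Let $0\le c'(e)=c'(\bar e)\le c(e)$, and define*
$$P'f(z)=\pi(z)^{-1}\sum_{e^-=z}c'(e)f(e^+).$$
*Suppose that nonnegative measures $a_z,\mu_z$ on $T$ satisfy $\mu=a+P'\mu$. For each $e$, let $U(e)$ be a set of pairwise incomparable nodes $w$ such that $\mu_{e^-}[w]\le\theta\mu_{e^+}[w]$. Then*
$$\sum_ec'(e)\sum_{w\in U(e)}\mu_{e^+}[w]^\beta\le W/\theta,\qquad\text{where } W=\sum_z\pi(z)\,|a_z|\,|\mu_z|^{\beta-1}.$$

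PROOF. Put
$$\phi_z(u)=\mu_z[u]^\rho,\qquad g_z(u)=\phi_z(u^\uparrow)-\sum_{y\text{ child of }u}\phi_z(y).$$
Since $\rho>1$, we have $g_z\ge0$. For every node $w$ and every nonnegative measure $\nu$,
$$\sum_{u\in T_w}g_z(u)\phi_z(u)=\phi_z(w^\uparrow)\phi_z(w),\qquad \sum_{u\in T_w}g_z(u)\nu[u]\le2\phi_z(w^\uparrow)\nu[w]. \tag{3.1}$$
The first sum telescopes. For the second, take a descending path $w=u_0,\dots,u_n$, and put $u_{-1}=w^\uparrow$ and $\phi_z(u_{n+1})=0$. Then $g_z(u_i)\le\phi_z(u_{i-1})-\phi_z(u_{i+1})$, so $g_z$ sums to at most $2\phi_z(w^\uparrow)$ along the path. This proves the inequality for point masses $\nu$, and hence for all $\nu$.

Next, for any two states $z,z'$,
$$\sum_ug_z(u)\phi_{z'}(u)=\phi_z(o)\phi_{z'}(o)+\sum_{u\ne o}\big(\phi_z(u^\uparrow)\phi_{z'}(u)-\phi_z(u)\phi_{z'}(u^\uparrow)\big).$$
The last sum is antisymmetric in $(z,z')$. As $c'$ is symmetric,
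$$\sum_ec'(e)\sum_ug_{e^-}(u)\big(\phi_{e^+}(u)-\phi_{e^-}(u)\big)=-\tfrac12\sum_ec'(e)\big(\phi_{e^+}(o)-\phi_{e^-}(o)\big)^2\le0. \tag{3.2}$$

Write $y^\rho-x^\rho=\rho x^{\rho-1}(y-x)+B(x,y)$ for $x,y\ge0$. Then
$$B(x,y)\ge0,\qquad B(x,y)\ge(\rho-1)x^\rho-\rho x^{\rho-1}y .$$
Also $\sum_{e^-=z}c'(e)(\mu_{e^+}-\mu_z)\ge-\pi(z)a_z$. Thus (3.2), followed by (3.1) with $w=o$, gives
$$\sum_ec'(e)\sum_ug_{e^-}(u)B(\mu_{e^-}[u],\mu_{e^+}[u])\le\rho\sum_z\pi(z)|\mu_z|^{\rho-1}\sum_ug_z(u)a_z[u]\le2\rho W. \tag{3.3}$$

Now let $w\in U(e)$, $z=e^+$ and $z'=e^-$. By (3.1),
$$\sum_{u\in T_w}g_z(u)B(\mu_z[u],\mu_{z'}[u])\ge(\rho-1-2\rho\theta)\,\phi_z(w^\uparrow)\phi_z(w)\ge\frac{\rho-1}2\,\mu_z[w]^\beta .$$
These sums are disjoint parts of the term of (3.3) corresponding to $\bar e$. The lemma follows. ∎

Choose $\beta\in(2,4]$ with $\gamma(1-1/\beta)<1$, and let $\theta$ be as in Lemma 3.2. Then choose an integer $R\ge2$ with
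$$R-(R-1)\gamma(1-1/\beta)\ge\gamma. \tag{3.4}$$
These numbers depend only on $\gamma$. Put $G=\sum_{j\ge0}(1-1/k)^jP^j$.

**LEMMA 3.3.** *Let each edge $e$ carry a set $A(e)\subset T$. Put $\alpha_z(u)=\mathbf P(u\in A(e_1)\mid Z_0=z)$ and $\eta=\mathbf E\,\#A(e_1)$. Suppose that*
$$(G^R\alpha)_{e^-}[u]\le\theta\quad\text{whenever }u\in A(e). \tag{3.5}$$
*Let $\ell$ be the largest length of a sequence $u_1<\dots<u_\ell$ with $u_i\in A(e_{j_i})$ for some $1\le j_1<\dots<j_\ell\le k$. Then*
$$\mathbf P(\ell\ge L)\le Ck\eta L^{-\gamma},\qquad L=1,2,\dots .$$

PROOF. Since $\mathbf P(\ell\ge1)\le k\eta$, we may assume that $L\ge R$. Put $M=L^\gamma$ and $n(e)=\#A(e)+\#A(\bar e)$, and define
$$c'(e)=c(e)(1-1/k)(1-n(e)/M)_+,\qquad \kappa(z)=\pi(z)-\sum_{e^-=z}c'(e).$$
The operator $P'$ describes the walk killed on crossing $e$ with probability $1-c'(e)/c(e)$. We have
$$\kappa(z)\ge\pi(z)/k,\qquad \sum_{e^-=z}c'(e)\,\#A(e)\le M\kappa(z). \tag{3.6}$$

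Let $U(e)$ be the set of minimal elements of $A(e)$, and let $H(e)=\bigcup_{u\in U(e)}T_u$. For $r\ge1$ define measures on $T$ by
$$a^1_z=\frac1{\pi(z)}\sum_{e^-=z}c'(e)1_{A(e)},\qquad \mu^r=\sum_{j\ge0}P'^{\,j}a^r,\qquad a^{r+1}_z=\frac1{\pi(z)}\sum_{e^-=z}c'(e)1_{H(e)}\mu^r_{e^+}.$$
Thus $\mu^r_z(w)$ is the expected number of tuples $1\le j_1<\dots<j_r$ such that the walk started at $z$ survives step $j_r$ and
$$w\in H(e_{j_1})\cap\dots\cap H(e_{j_{r-1}})\cap A(e_{j_r}).$$
Since $a^1\le\alpha$ and $a^{r+1}\le P'\mu^r\le\mu^r$, we have $\mu^r\le G^r\alpha\le G^R\alpha$ for $r\le R$.

Put
$$W_r=\sum_z\pi(z)|a^r_z|\,|\mu^r_z|^{\beta-1},\qquad Q_r=\sum_ec'(e)\sum_{w\in U(e)}\mu^r_{e^+}[w]^\beta,\qquad Q_0=\eta .$$
By (3.5), each $w\in U(e)$ satisfies $\mu^r_{e^+}[w]\le1$ or $\mu^r_{e^-}[w]\le\theta\mu^r_{e^+}[w]$. Lemma 3.2 therefore yields
$$Q_r\le\eta+W_r/\theta,\qquad 1\le r\le R. \tag{3.7}$$

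With $f(z)=|\mu^r_z|$ we have $|a^r|=f-P'f$, so
$$W_r=\sum_z\kappa(z)f(z)^\beta+\sum_ec'(e)f(e^-)^{\beta-1}\big(f(e^-)-f(e^+)\big).$$
The last sum is nonnegative, as one sees by pairing $e$ with $\bar e$. By (3.6), it follows that
$$\sum_ec'(e)\,\#A(e)\,|\mu^r_{e^-}|^\beta\le MW_r .$$
The definition of $a^{r+1}$ and Hölder's inequality now give, for $r\ge0$,
$$W_{r+1}\le Q_r^{1/\beta}(MW_{r+1})^{1-1/\beta},\qquad\text{that is,}\qquad W_{r+1}\le M^{\beta-1}Q_r .$$
Together with (3.7), this shows that $Q_r\le C\eta M^{r(\beta-1)}$ for $r\le R$. By (3.6), the symmetry of $c'$, and Hölder's inequality again,
$$\sum_z\pi(z)|\mu^R_z|\le k\sum_z\kappa(z)|\mu^R_z|=k\sum_z\pi(z)|a^R_z|\le kQ_{R-1}^{1/\beta}\eta^{1-1/\beta}\le Ck\eta M^{(R-1)(1-1/\beta)}.$$

Consider a trajectory with $\ell\ge L$ and $\sum_{j=1}^kn(e_j)\le M/2$. It survives $k$ steps with probability at least $1/8$. It then contributes at least $\binom LR$ to the count defining $|\mu^R|$. Hence
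$$\mathbf P(\ell\ge L)\le4k\eta/M+Ck\eta M^{(R-1)(1-1/\beta)}L^{-R}.$$
It remains to use (3.4). ∎

PROOF OF THEOREM 3.1. Put
$$\alpha_z(u)=\mathbf E(\xi(e_1,u)^q\mid Z_0=z),\qquad \nu=G^R\alpha,\qquad \sigma=\mathbf E\sum_u\xi(e_1,u)^q .$$
Then $\mathbf E|\nu_{Z_0}|=k^R\sigma$. Let $\delta=\theta k^{-R-3}$ and
$$\mathcal K(z)=\{u:\nu_z[u]>\delta|\nu_z|\}.$$
This set has at most $1/\delta$ nodes at each depth.

For $\lambda\in\{2^i:i\in\mathbb Z\}$, put
$$A_\lambda(e)=\{u\notin\mathcal K(e^-):\lambda\le\xi(e,u)<2\lambda\}\quad\text{if }\ \delta|\nu_{e^-}|\le\theta\lambda^q,$$
and $A_\lambda(e)=\emptyset$ otherwise. The measures associated with $A_\lambda$ in Lemma 3.3 are at most $\lambda^{-q}\alpha$, so (3.5) holds. Let $\ell_\lambda$ and $\eta_\lambda$ be the corresponding quantities of that lemma. Since $\ell_\lambda\le m+1$,
$$\mathbf E\ell_\lambda^q\le Cm^{q-\gamma}k\eta_\lambda,\qquad \sum_\lambda\lambda^q\eta_\lambda\le\sigma. \tag{3.8}$$

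If a term $\xi(e,u)$ of $Y$ has $u$ in none of the sets $A_\lambda(e)$, then $\xi(e,u)^q\le2^qk^{-R-3}|\nu_{e^-}|$. The sum of such terms is therefore at most
$$Y_0=2\sum_{j=1}^k\big(k^{-R-3}|\nu_{Z_{j-1}}|\big)^{1/q},$$
and $\mathbf EY_0^q\le8\sigma$. Thus $Y\le Y_0+2\sum_\lambda\lambda\ell_\lambda$.

Let $b=\max_\lambda\lambda\ell_\lambda$. The terms with $\lambda>b$ vanish, and those with $\lambda\le b/(m+1)$ add up to at most $2b$. Hence $\sum_\lambda\lambda\ell_\lambda\le Cb\log m$. Finally, $b^q\le\sum_\lambda\lambda^q\ell_\lambda^q$, and (3.8) completes the proof. ∎

REMARK. Lemma 3.3 is false for $\gamma>2$. Let the depth perform a simple random walk, let each downward step choose at random among very many children, and let $A(e)$ consist of the child chosen. Then $\ell$ is of order $\sqrt k$. This is also the order of the number of records of a continuous symmetric random walk (Sparre Andersen, 1954). By contrast, unrestricted increasing subsequences of symmetric random walks can be polynomially longer than $\sqrt k$ (Pemantle and Peres, 2017).

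## 4. Moment bounds for sums along the branches of a tree

Let all leaves of $T$ have depth $m$. For $x\in\mathbb R^{T\setminus\{o\}}$, put
$$N(x)=\max_{\omega\text{ leaf}}\Big|\sum_{o<u\le\omega}x_u\Big|,\qquad N_u(x)=\max_{w\text{ child of }u}|x_w|,$$
with $N_u=0$ at leaves. Hölder's inequality bounds $N$ by $m^{1-1/q}(\sum_uN_u^q)^{1/q}$. For reversible walks the factor can be made almost constant.

**THEOREM 4.1.** *For $m\ge2$ and every flow $v$ in $\mathbb R^{T\setminus\{o\}}$,*
$$\Lambda(N)\le Cm^{1-\gamma/q}\log m\,\Big(\sum_u\Lambda(N_u)^q\Big)^{1/q}+C_m\|v^*\|_q .$$
*The constants do not depend on the network or on the degrees in $T$.*

PROOF. Write $\Lambda_0=(\sum_u\Lambda(N_u)^q)^{1/q}$. Let $K$ be the least power of 2 with $K^{1/2-1/q}\ge m$. It suffices to bound $\|N(S_t)\|_q$ when $t$ is a power of 2. For $t<K$, the triangle inequality gives the bound $C_m\|v^*\|_q$. So let $t=K\tau$ with $\tau$ an integer.

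For an interval $J$, let $\xi_J(u)$ be the maximum of $N_u(S(J'))$ over subintervals $J'\subset J$. By Lemma 2.1, if $|J|$ is a power of 2, then
$$\mathbf E\sum_u\xi_J(u)^q\le C|J|^{q/2}\Lambda_0^q. \tag{4.1}$$
Divide $(0,t]$ into the *cells* $I_j=((j-1)\tau,j\tau]$, $1\le j\le K$, and put
$$\Xi=\max_j\Big(\sum_u\xi_{I_j}(u)^q\Big)^{1/q},\qquad \Xi_0=\max_u\xi_{(0,t]}(u).$$
By (4.1) and the choice of $K$,
$$m\|\Xi\|_q+\|\Xi_0\|_q\le C\sqrt t\,\Lambda_0. \tag{4.2}$$

*Foreseen nodes.* For $k=1,2,4,\dots,K$, form the network with the same states whose edges are the paths of length $2t/k$, weighted by their stationary probabilities. Apply Theorem 3.1 to it, with $2k$ in place of $k$ and with $\xi=\xi_{(0,2t/k]}$, regarded as a function of the path and the node. This gives sets $\mathcal K_k(z)$.

The *windows* $(w,w+2t/k]$, with $w$ a nonnegative multiple of $t/k$, form two sequences of consecutive disjoint intervals. Each sequence is a stationary walk on the new network. Let $Y_k$ and $Y_k'$ be the variables of Theorem 3.1 for these two walks. By (4.1), and because $\sum_kk^{1/q-1/2}$ converges over powers of 2,
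$$\sum_k\big(\|Y_k\|_q+\|Y_k'\|_q\big)\le Cm^{1-\gamma/q}\log m\,\sqrt t\,\Lambda_0. \tag{4.3}$$

Let $\mathcal L_j$ consist of the following nodes and all their ancestors:

- the root;
- the elements of $\mathcal K_k(Z_{(j-1)\tau})$ and of $\mathcal K_k(Z_{j\tau})$, for all $k$;
- the nodes $u$ with $\xi_{I_j}(u)^q>K^{-q}\sum_w\xi_{I_j}(w)^q$.

Then $\#\mathcal L_j\le C_m$. The set $\mathcal L_j$ is determined by the steps in $I_j$, and it is unchanged when these steps are reversed.

*Decomposition along a branch.* Fix a branch $o=u_0<u_1<\dots<u_m$. Let $n$ be the largest $i$ with $u_i\in\bigcup_j\mathcal L_j$. For $i\le n$, let $a_i$ and $b_i$ be the first and last $j$ with $u_i\in\mathcal L_j$. Then
$$1=a_0\le\dots\le a_n\le b_n\le\dots\le b_0=K .$$
We split the sum $\sum_{i=1}^m\sum_{j=1}^KS(I_j)_{u_i}$ into six parts. Each is bounded in absolute value by a random variable that does not depend on the branch.

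(a) *Either $i>n+1$, or $i\le n+1$ and $j\notin[a_{i-1},b_{i-1}]$.* Here $u_{i-1}\notin\mathcal L_j$, so each term is at most $\Xi/K$. The total is at most $m\Xi$.

(b) *$i=n+1$ and $a_n\le j\le b_n$.* The total is at most $\Xi_0$.

(c) *$i\le n$ and $j\in\{a_i,b_i\}$.* The total is at most $2m\Xi$.

(d) *$i\le n$ and $a_i<j<b_i$.* Here $u_i$ lies both in $\mathcal A_j=\bigcup_{h<j}\mathcal L_h$ and in $\mathcal B_j=\bigcup_{h>j}\mathcal L_h$. The total is at most
$$m\sum_j\ \max_{u\in\mathcal A_j\cap\mathcal B_j,\ u\ne o}|S(I_j)_u| .$$
By Lemma 2.2, this has $L^q$ norm at most $C_m\sqrt t\,\|v^*\|_q$.

(e) *$i\le n$ and $a_{i-1}\le j<a_i$.* For a given $i$, these cells form an interval $J_i$. The nonempty $J_i$ are disjoint and occur in increasing order. The total is at most $\sum_iN_{u_{i-1}}(S(J_i))$. At most one nonempty $J_i$ has $a_{i-1}=1$, and it contributes at most $\Xi_0$.

For any other nonempty $J_i$, choose $k$ with $t/(2k)<|J_i|\le t/k$. Let $w$ be the largest multiple of $t/k$ not exceeding $(a_{i-1}-1)\tau$. Assign $J_i$ to the window $W=(w,w+2t/k]$, which contains it. Then $N_{u_{i-1}}(S(J_i))\le\xi_W(u_{i-1})$. Moreover, $w$ is an endpoint of a cell preceding $I_{a_{i-1}}$, so
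$$u_{i-1}\notin\mathcal K_k(Z_w).$$

At most two intervals are assigned to any window. Keep the one with the larger value of $\xi_W(u_{i-1})$. Within each of the two sequences of windows of a given length, the retained terms form an admissible sum in Theorem 3.1. Hence part (e) is at most
$$\Xi_0+2\sum_k(Y_k+Y'_k).$$

(f) *$i\le n$ and $b_i<j\le b_{i-1}$.* This is part (e) for the walk reversed about $t/2$. It is bounded by a variable with the same distribution.

The theorem now follows from (4.2), (4.3) and the bound in (d). ∎

## 5. A reduction of the second moment to a higher one

Theorem 4.1 needs $q>2$, whereas (1.2) concerns second moments. The following result connects the two in any normed space.

**THEOREM 5.1.** *Suppose that, for all networks, all flows $v$ in a normed space $\mathcal X$ and all $t$,*
$$\mathbf E\|S_t\|^q\le B^qt^{q/2}\,\mathbf E\|v(e_1)\|^q. \tag{5.1}$$
*Then, for all networks, flows and $t$,*
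$$\mathbf E\max_{0\le s\le t}\|S_s\|^2\le CB^2t\,\mathbf E\|v(e_1)\|^2. \tag{5.2}$$

In the next two lemmas, (5.1) is assumed. The network is connected, has a distinguished state $\partial$, and its weights need not be normalized. For the walk started at $\partial$, let $\sigma$ be the first return time, and put $S^*=\max_{s\le\sigma}\|S_s\|$.

**LEMMA 5.2.** *Let $n$ be a power of 2. Suppose that, from every state, the walk visits $\partial$ at one of the times $0,\dots,n$ with probability at least $1/2$. Then*
$$\pi(\partial)\,\mathbf E(S^*)^q\le CB^qn^{q/2-1}\sum_ec(e)\|v(e)\|^q .$$

PROOF. Normalize the weights and consider the stationary walk. Sum the values of $(S^*)^q$ over the excursions from $\partial$ that begin at the times $0,\dots,n-1$. The expectation of this sum is $n\pi(\partial)\mathbf E(S^*)^q$.

These excursions are disjoint and end by the first time $\sigma'\ge n$ at which the walk is at $\partial$. With $V$ as in Lemma 2.1, the $q$th root of the sum is therefore at most
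$$V((0,n])+\sum_{j\ge1}1_{\{\sigma'>jn\}}V((jn,(j+1)n]).$$
Given $Z_{jn}$, the event $\{\sigma'>jn\}$ is independent of the later steps. By reversibility, its conditional probability is at most $2^{-(j-1)}$. By Lemma 2.1 and (5.1), the displayed expression thus has $L^q$ norm at most $CB\sqrt n\,(\mathbf E\|v(e_1)\|^q)^{1/q}$. ∎

**LEMMA 5.3.** *If $\|v(e)\|\le1$ for all $e$, then $\pi(\partial)\,\mathbf E(S^*)^2\le CB^2\sum_ec(e)$.*

PROOF. Define the *level* of a state as the least $i\ge0$ such that the walk from that state visits $\partial$ by time $2^i$ with probability at least $1/2$. The level of an edge is the larger of the levels of its ends.

Let $I$ be the largest level met on the excursion from $\partial$. By the strong Markov property, $\mathbf P(I\ge i)\le2\mathbf P(\sigma>2^{i-1})$ for $i\ge1$. The formula for the mean return time then gives
$$\mathbf E2^I\le C\,\mathbf E\sigma=C\sum_ec(e)/\pi(\partial). \tag{5.3}$$

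Let $v_i$ equal $v$ on the edges of level $i$ and $0$ elsewhere. Let $S^*_i$ be the corresponding maximum, and let $c_i$ be the total weight of the edges of level $i$.

Observe the walk only at the states of level at most $i$. The result is the walk on a smaller network with the same values $\pi(z)$. In that network, the passages through states of higher level are replaced by new edges, which carry zero flow. The variable $S_i^*$ is unchanged, and Lemma 5.2 applies with $n=2^i$. Hence
$$\pi(\partial)\,\mathbf E(S_i^*)^q\le CB^q2^{i(q/2-1)}c_i .$$
So the variable $Q=\sum_i2^{-i(q/2-1)}(S_i^*)^q$ satisfies
$$\mathbf EQ\le CB^q\sum_ec(e)/\pi(\partial). \tag{5.4}$$

By Hölder's inequality,
$$S^*\le\sum_{i\le I}S_i^*\le C\,2^{I(1/2-1/q)}Q^{1/q}.$$
Consequently $\mathbf E(S^*)^2\le C(\mathbf E2^I)^{1-2/q}(\mathbf EQ)^{2/q}$. Now use (5.3) and (5.4). ∎

PROOF OF THEOREM 5.1. Start with a normalized network. Add a state $\partial$, joined to each $z$ in both directions by an edge of weight $\pi(z)/t$ and zero flow. Then $\pi(\partial)=1/t$.

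An excursion from $\partial$ runs the original stationary walk for an independent geometric number of steps. This number is at least $t$ with probability $(t/(t+1))^t>1/3$. Therefore
$$\mathbf E\max_{s\le t}\|S_s\|^2\le3\,\mathbf E(S^*)^2.$$

Let $h>0$ and $n_e=\max(1,\lceil\|v(e)\|/h\rceil)$. Replace each pair $e,\bar e$ by a path of $n_e$ such pairs, with weights $n_ec(e)$ and flows $\pm v(e)/n_e$. The edges at $\partial$ are unaffected.

The new walk enters the path replacing $e$ with probability proportional to $n_ec(e)$, and it crosses that path before turning back with probability $1/n_e$. An incomplete crossing contributes zero flow. So the complete crossings reproduce the old walk, and $S^*$ can only increase. Lemma 5.3, applied to the new flow divided by $h$, gives
$$\mathbf E\max_{s\le t}\|S_s\|^2\le CB^2th^2\Big(\sum_en_e^2c(e)+2/t\Big),$$
where the sum is over the original edges. Let $h\to0$. ∎

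Subdividing edges and observing a walk on a subset are standard network operations; see Lyons and Peres (2016), Chapter 2. The decomposition by levels is in the spirit of the extrapolation arguments of Burkholder and Gundy (1970).

## 6. Spaces of Markov type 2 with nearly ballistic martingales

**THEOREM 6.1.** *For every $\varepsilon>0$ there are a separable Banach space $\mathcal X$ and constants $M,c>0$ with the following properties.*

(i) *For every network, every flow in $\mathcal X$ and every $t$,*
$$\mathbf E\max_{s\le t}\|S_s\|^2\le M^2t\,\mathbf E\|v(e_1)\|^2 .$$
*In particular, $\mathcal X$ has Markov type 2.*

(ii) *There is a dyadic martingale in $\mathcal X$ such that, at every point of the probability space, $\|d_j\|\le1$ and $\|f_n\|\ge cn^{1-\varepsilon}$ for all $j,n$.*

*Consequently, for every $p\in(1,2]$ there is a Banach space of Markov type 2 that has no equivalent $p$-smooth norm.*

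PROOF. Choose $q$ and $\gamma$ so close to 2 that $1-\gamma/q<\varepsilon/2$. Then fix $m$ so large that $m^{\varepsilon/2}\ge2$ and the coefficient $Cm^{1-\gamma/q}\log m$ in Theorem 4.1 is at most $m^{\varepsilon/2}$.

Let $x$ be a finitely supported real function on the nodes of the infinite binary tree other than the root. For $j\ge0$ and a node $u$ whose depth is divisible by $m^j$, put
$$N_{j,u}(x)=\max_w\Big|\sum_{u<y\le w}x_y\Big|,$$
where $w$ runs over the descendants of $u$ lying $m^j$ levels below it. Let $\mathcal X$ be the completion of the finitely supported functions under the norm
$$\|x\|=\Big(\sum_{j\ge0}m^{-\varepsilon qj}\sum_uN_{j,u}(x)^q\Big)^{1/q}. \tag{6.1}$$

(i) By Theorem 5.1, it suffices to prove (5.1). By density, we may assume that the values of $v$ are finitely supported. Put
$$\Sigma_j=\sum_u\Lambda(N_{j,u})^q,\qquad E_j=\mathbf E\sum_uN_{j,u}(v(e_1))^q .$$
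Lemma 2.2, with $\mathcal A=\mathcal B$ the two children of $u$, gives $\Sigma_0\le CE_0$.

Let $j\ge1$, and let $u$ have depth divisible by $m^j$. The descendants of $u$ lying $0,m^{j-1},2m^{j-1},\dots,m^j$ levels below it form a tree $T$ of depth $m$ with root $u$. To each other node $w$ of $T$, attach the sum of $x$ over the last $m^{j-1}$ nodes of the path to $w$. This is a linear function of $x$.

For this tree, the seminorm $N$ of section 4 is $N_{j,u}$, and the seminorms $N_w$ at the non-leaves are $N_{j-1,w}$. Each $N_{j-1,w}$ occurs for exactly one $u$. Raising the bound of Theorem 4.1 to the power $q$ and summing over $u$, we obtain
$$\Sigma_j\le2^{q-1}m^{\varepsilon q/2}\,\Sigma_{j-1}+C_mE_{j-1}.$$
Since $2^{q-1}m^{-\varepsilon q/2}\le1/2$, iteration gives
$$\sup_tt^{-q/2}\,\mathbf E\|S_t\|^q\le\sum_jm^{-\varepsilon qj}\Sigma_j\le C_m\sum_jm^{-\varepsilon qj}E_j=C_m\,\mathbf E\|v(e_1)\|^q .$$
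This is (5.1).

(ii) Let $r_1,r_2,\dots$ be independent random signs, and let $u_0$ be the root. Given $u_{s-1}$, with children $u'$ and $u''$, put
$$d_s=\tfrac12r_s(1_{\{u'\}}-1_{\{u''\}}).$$
Let $u_s$ be the child at which $d_s$ is positive. The $d_s$ are differences of a dyadic martingale.

For each $j$, exactly one of the numbers $N_{j,u}(d_s)$ is nonzero, and it equals $1/2$. So
$$\|d_s\|^q=2^{-q}\sum_jm^{-\varepsilon qj}\le1 .$$
Given $n$, let $j$ be the least integer with $m^j\ge n$. The sum of $f_n$ along any path of length $m^j$ from the root through $u_n$ is $n/2$. Hence
$$\|f_n\|\ge m^{-\varepsilon j}n/2\ge\tfrac12m^{-\varepsilon}n^{1-\varepsilon}.$$

Finally, (ii) contradicts (1.1) whenever $1-\varepsilon>1/p$. ∎

The norm (6.1) is a weighted, multiscale relative of the tree space of James (1974). The idea that norms built from sums over intervals can have type 2 while failing martingale inequalities comes from Pisier and Xu (1987). Their spaces are nonreflexive, so by OpenAI (2026) they do not have Markov type 2.

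## 7. Optimality and applications

One cannot choose a single space in Theorem 6.1 for all $\varepsilon$. Indeed, OpenAI (2026) proved that every real Banach space of Markov type greater than 1 is superreflexive. By Pisier (1975), such a space satisfies (1.1) for some $p>1$. Its martingales with bounded differences therefore satisfy $\mathbf E\|f_n\|=O(n^{1/p})$.

The two results together determine how much smoothness Markov type 2 provides. It always gives some power type $p>1$, and this $p$ can be forced arbitrarily close to 1.

Ball (1992) proved that Lipschitz maps from subsets of a space of Markov type 2 into a Banach space with modulus of convexity of power type 2 extend to the whole space, with a bounded loss in the Lipschitz constant. Theorem 6.1 thus has the following consequence.

**COROLLARY 7.1.** *For every $p\in(1,2]$ there is a Banach space $\mathcal X$ with no equivalent $p$-smooth norm and with the following property. For each $1<r\le2$, every Lipschitz map from a subset of $\mathcal X$ into $L^r$ extends to $\mathcal X$, with its Lipschitz constant multiplied by a factor depending only on $\mathcal X$ and $r$.*

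So the extension property into Hilbert space does not characterize 2-smoothness either.

There is also a dual statement. Inequality (7.1) below is a Cesàro form of Ball's linear Markov cotype 2 inequality; compare Mendel and Naor (2014).

**COROLLARY 7.2.** *For every $r\in[2,\infty)$ there are a Banach space $\mathcal Y$, having no equivalent norm with modulus of convexity of power type $r$, and a constant $M$ with the following property. For every network, every $\mathcal Y$-valued function $g$ of the state and every $t$, the average $y=t^{-1}\sum_{s=0}^{t-1}P^sg$ satisfies*
$$t\,\mathbf E\|y(Z_1)-y(Z_0)\|^2\le M^2\,\mathbf E\|g(Z_t)-g(Z_0)\|^2. \tag{7.1}$$

PROOF. Take $\mathcal Y=\mathcal X^*$, with $\mathcal X$ from Theorem 6.1 and $\varepsilon<1/r$. An equivalent norm on $\mathcal Y$ with modulus of convexity of power type $r$ would, by duality, give an equivalent $r/(r-1)$-smooth norm on $\mathcal X$. This is impossible.

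For a flow $v$ in $\mathcal X$, reversibility and stationarity give
$$\mathbf E\langle v(e_1),y(Z_1)-y(Z_0)\rangle=2\,\mathbf E\langle v(e_1),y(Z_1)\rangle=\frac2t\,\mathbf E\langle S_t,g(Z_t)\rangle=\frac1t\,\mathbf E\langle S_t,g(Z_t)-g(Z_0)\rangle .$$
Apply the Cauchy–Schwarz inequality and Theorem 6.1(i). Then take the supremum over flows with $\mathbf E\|v(e_1)\|^2\le1$. Since $y(e^+)-y(e^-)$ is itself a flow, this supremum of the left-hand side equals $(\mathbf E\|y(Z_1)-y(Z_0)\|^2)^{1/2}$. ∎
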